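\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Harnack inequality and Ricci curvature]{On the Harnack inequality for non-divergence
elliptic equations under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B45, 35B53, 35J15, 53C21, 58J05}
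\keywords{Harnack inequality, Liouville theorem, non-divergence equations, Ricci curvature,
unbounded drift}

\begin{document}

\begin{abstract}
Cabr\'e proved the Krylov--Safonov Harnack inequality on complete manifolds with nonnegative
sectional curvature. We show that nonnegative Ricci curvature is not enough, in any dimension
$n\geq 3$. There are smooth metrics on $\R^n$ with nonnegative Ricci curvature, arbitrarily close to
the Euclidean metric in a global H\"older norm, for which a uniformly elliptic equation in
non-divergence form has a bounded nonconstant solution. We also prove that nonnegative Ricci
curvature is enough when the ellipticity ratio is close to one, and that the admissible ratios
shrink to one as the dimension grows.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

In this paper we decide whether the Krylov--Safonov theory holds on Riemannian manifolds with
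nonnegative Ricci curvature. The main tool for non-divergence equations on manifolds is the method
of sliding paraboloids. It goes back to Cabr\'e \cite{Cab} and Savin \cite{Sa}, and Le \cite{Le}
showed that it tolerates both Monge--Amp\`ere type degeneracy and unbounded lower order terms.
On manifolds, however, the method needs information on sectional curvatures. We show that this is
not a defect of the method: with a lower bound on the Ricci curvature alone, the Harnack
inequality is false.

We first recall the setting. Let $(M,g)$ be a complete connected Riemannian manifold of dimension
$n$, with Hessian $\nabla^2$. We consider the operators
\begin{equation}\label{Leq}
Lu=\trace(A\nabla^2u),
\end{equation}
where $A(x)$ is a symmetric endomorphism of $T_xM$ with
\begin{equation}\label{ellip}
I\leq A(x)\leq KI\quad\text{for all } x\in M.
\end{equation}
We call $K$ the ellipticity ratio. The Harnack inequality asserts that
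\begin{equation}\label{HI}
\sup_{B_R}u\leq C\inf_{B_R}u\quad\text{whenever } u\in C^2(B_{2R}),\ u\geq 0\text{ and }Lu=0
\text{ in }B_{2R},
\end{equation}
with $C$ independent of $u$ and of the geodesic ball $B_R$. It implies H\"older estimates, and it
implies the Liouville theorem that bounded solutions on $M$ are constant. In $\R^n$, (\ref{HI})
holds with $C=C(n,K)$ by the theorem of Krylov and Safonov \cite{KS}.

\subsection{On sectional curvature}
Cabr\'e \cite{Cab} proved (\ref{HI}), with $C=C(n,K)$, when the sectional curvature is nonnegative.
He slides the functions $-\frac a2 d(\cdot,y)^2$ from below until they touch the graph of $u$.
Curvature enters this argument twice. The first time is in the Jacobian of the map from contact
points to vertices, and here $\Ric\geq0$ suffices. The second time is in using the equation at a
contact point. This needs an upper bound for $Ld(\cdot,y)^2$, while $\Ric\geq 0$ bounds only
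$\Delta d(\cdot,y)^2$.

Kim \cite{Kim} weakened the hypothesis to the nonnegativity of Pucci's minimal operator applied to
the Jacobi operators $R(\cdot,e)e$. For $K>1$ and $n\geq3$, this is stronger than $\Ric\geq0$.
Wang and Zhang \cite{WZ} developed the sliding method under a lower Ricci bound, but their
estimates for general $L$ still involve the full Hessian of the distance. The parabolic estimates
of Kim and Lee \cite{KL}, and the recent ones of Jeffres and Li \cite{JL} for fully nonlinear
equations, also assume bounds on the sectional curvature.

\subsection{On Ricci curvature}
For other equations, $\Ric\geq 0$ is the natural hypothesis. It gives the Liouville theorem and the
Harnack inequality for harmonic functions, by Yau \cite{Yau} and Cheng and Yau \cite{CY}. It also
gives them for all uniformly elliptic operators in divergence form, by Grigor'yan \cite{Gr} and
Saloff-Coste \cite{SC}. For $n=2$, the Ricci and sectional conditions coincide. For $n\geq3$, to our
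knowledge, it has remained open since \cite{Cab} whether $\Ric\geq0$ implies (\ref{HI}).

\subsection{Unbounded drift via concentration of curvature}
In coordinates, (\ref{Leq}) reads
$$Lu=a^{ij}u_{ij}-a^{ij}\Gamma^k_{ij}u_k .$$
The Christoffel symbols thus act as a drift. A drift in $L^n$ is harmless, by Safonov \cite{Safo};
see also \cite{Le}. We construct metrics with positive Ricci curvature whose Christoffel symbols
produce a drift of fixed size on a half-space, however little curvature is available. The
construction takes place in dimension three and has three parts.
\begin{list}{}{\setlength{\leftmargin}{1cm}}
\item {\bf Concentration of curvature.} Positive Ricci curvature in a cube can be moved into a thin
tube. Doing this along the three axes in turn moves it into $N^3$ small cubes. In scale invariant
units, the lower bound for the curvature is multiplied by $cN^{-3/4}$.
\item {\bf Concentration of the Hessian.} A function is a strict subsolution for some $L$ wherever
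its Hessian has a positive eigenvalue comparable to its norm. The set where this fails can be
pushed into the same $N^3$ cubes. These cubes form a product set, so the Hessian is multiplied by
only $CN^{-1}$ in scale invariant units.
\item {\bf Last step.} After finitely many repetitions, the curvature catches up with the Hessian.
The Christoffel symbols of one more tube then remove the remaining bad set.
\end{list}
The number of repetitions depends on the initial curvature. The ellipticity ratio does not.

\subsection{Statement of the main results}
Let $\delta$ be the Euclidean metric. For a matrix valued function $h$ on $\R^n$, put
$$\|h\|_{C^{1/4}}=\sup|h|+\sup_{x\neq y}\frac{|h(x)-h(y)|}{|x-y|^{1/4}}.$$
Our main result is the following.

\begin{thm}[Failure of the Harnack inequality and of the Liouville theorem]\label{mainthm}
There is an absolute constant $K_0$ with the following property. For every $n\geq3$ and $\e>0$,
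there exist
\begin{enumerate}
\item[(i)] a smooth complete metric $g$ on $\R^n$ with $\Ric(g)\geq0$ and
$\|g-\delta\|_{C^{1/4}}\leq\e$,
\item[(ii)] a smooth field $A$ satisfying (\ref{ellip}) with $K=K_0$, and
\item[(iii)] a smooth solution $u$ of $Lu=0$ in $\R^n$ with $|u|\leq1$,
\end{enumerate}
such that $u(x)\to\pm1$ uniformly as $x_1+x_2+x_3\to\pm\infty$. When $n=3$, we have $\Ric(g)>0$.
\end{thm}

\begin{rem}
For the solution $1+u$, the supremum over $B_R(0)$ tends to $2$ and the infimum tends to $0$ as
$R\to\infty$. Hence (\ref{HI}) fails for every $C$. Moreover, $u(Rx)$ solves an equation of the same
type for the metric $g(Rx)$, which has nonnegative Ricci curvature and is uniformly $\e$-close to
$\delta$. As $R\to\infty$, these solutions converge to a discontinuous function. Hence there is no
local estimate for any modulus of continuity either, even when the volumes of all balls are
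almost Euclidean.
\end{rem}

The failure requires an ellipticity ratio bounded away from one. Our second result needs no
assumption on volumes and no continuity of $A$.

\begin{thm}[Harnack inequality for small ellipticity ratio]\label{smallthm}
For each $n\geq2$ there is $\e_n>0$ with the following property. If $(M,g)$ is complete with
$\Ric\geq0$, and (\ref{ellip}) holds with $K=1+\e_n$, then (\ref{HI}) holds with $C=C(n)$.
\end{thm}

The number $\e_n$ must depend on the dimension.

\begin{thm}[Dependence on the dimension]\label{dimthm}
Let $m\geq5$, $n\geq 2m+2$ and $K=\frac{\sqrt m+2}{\sqrt m-2}$. There are a complete
$n$-dimensional manifold with $\Ric\geq0$ and a smooth field $A$ satisfying (\ref{ellip}) for which
(\ref{HI}) fails for every $C$.
\end{thm}

\begin{rem}
Let $K_*(n)$ be the supremum of those $K$ for which (\ref{HI}) holds, with $C=C(n,K)$, on all
complete $n$-manifolds with $\Ric\geq0$. Then $K_*(2)=\infty$ by \cite{Cab}. Our theorems give, for
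an absolute constant $C$,
$$1<K_*(n)\leq 1+\frac{C}{\sqrt n}\qquad\text{for all } n\geq3.$$
We do not determine the value of $K_*(n)$, nor whether the order $n^{-1/2}$ is sharp.
\end{rem}

Several ideas used here have earlier sources. Pushing the bad set of a function into a small set
is in the spirit of Pucci's examples for the Aleksandrov estimate \cite{Pu} and of the laminates of
Conti, Faraco and Maggi \cite{CFM}. Strict positivity of the Ricci curvature was spent repeatedly, to
insert finer and finer geometry, by Hupp, Naber and Wang \cite{HNW}, for a different purpose.
Theorem \ref{smallthm} is a perturbation result of Cordes type \cite{Co}, and its last step is the
growth lemma argument of Landis and Safonov; see \cite{Safo80}. The metrics in
Theorem \ref{dimthm} are doubly warped products of the kind used by Nabonnand \cite{Na} and
Wei \cite{Wei}.

In the proof of Theorem \ref{mainthm}, the letters $c$ and $C$ denote positive absolute constants.
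In the proof of Theorem \ref{smallthm}, they may depend on $n$. Unnumbered constants can change
between occurrences.

Section \ref{Prelim_sec} collects notation and background. In Section \ref{curv_sec} we concentrate
the linearized Ricci curvature. In Section \ref{sub_sec} we construct a metric and a subsolution in
one cube. Theorems \ref{mainthm} and \ref{dimthm} are proved in Section \ref{fail_sec}, and
Theorem \ref{smallthm} is proved in Section \ref{Harnack_sec}.

\section{Preliminaries}\label{Prelim_sec}

\subsection{Notation}
We write $Q_t=[-t,t]^3$ and $\one=(1,1,1)$. A metric on a subset of $\R^3$ is identified with its
matrix of coefficients. The symbol $D$, and subscripts on scalar functions, denote Euclidean
derivatives. Thus
$$(\nabla_g^2v)_{ij}=v_{ij}-\Gamma_{ij}^k(g)v_k.$$
For a matrix $S$, $|S|$ is the operator norm. We put $\|h\|_{C^2}=\sup(|h|+|Dh|+|D^2h|)$.

We fix two functions of one variable with values in $[0,1]$:
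$$\chi\in C_c^\infty(-2,2)\ \text{ with }\chi=1\text{ on }[-1,1],\qquad
\xi\in C_c^\infty(-1,1)\ \text{ with }\int\xi=1.$$
Since $\chi\geq0$ and $\chi''$ is bounded, we have $(\chi')^2\leq C\chi$.

\subsection{Rescaling and linearization}
The {\it rescaling} of a pair $(g,v)$ at the point $z$ by the factor $\lambda$ is
$$\hat g(x)=g(z+\lambda x),\qquad \hat v(x)=\lambda^{-1}v(z+\lambda x).$$
At corresponding points, we have the matrix identities
\begin{equation}\label{scaling}
D\hat v=Dv,\qquad \nabla^2_{\hat g}\hat v=\lambda\nabla_g^2v,\qquad \Ric(\hat g)=\lambda^2\Ric(g).
\end{equation}
For a symmetric tensor $h$, let $\cR(h)$ and $\cH(h)$ be the derivatives at $t=0$ of
$\Ric(\delta+th)$ and of $\nabla^2_{\delta+th}(x_1+x_2+x_3)$. They are given by
\begin{align*}
\cR_{ij}(h)&=\frac12\sum_k\left(\p_i\p_kh_{kj}+\p_j\p_kh_{ki}-\p_k\p_kh_{ij}-\p_i\p_jh_{kk}\right),\\
\cH_{ij}(h)&=\frac12\sum_k\left(\p_kh_{ij}-\p_ih_{jk}-\p_jh_{ik}\right).
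\end{align*}

\begin{lem}[Linearization]\label{lin_lem}
Let $h$ be a smooth, compactly supported symmetric tensor on $\R^3$. There is $\eta_h>0$ with the
following property. If $\|g-\delta\|_{C^2}\leq2\eta_h$ and $|Dv-\one|\leq\eta_h$ in a cube, and
$0<r\leq\eta_h$, then in that cube $g+rh$ is a metric and
$$|\Ric(g+rh)-\Ric(g)-r\cR(h)|\leq \frac r4,\qquad
|\nabla^2_{g+rh}v-\nabla_g^2v-r\cH(h)|\leq\frac r4 .$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{lin_lem}]
The Ricci tensor is a smooth function of $(g,Dg,D^2g)$, and $\Gamma_{ij}^kv_k$ is a smooth function
of $(g,Dg,Dv)$. Hence, for $0\leq t\leq r$, the $t$-derivatives of $\Ric(g+th)$ and
$\nabla^2_{g+th}v$ differ from $\cR(h)$ and $\cH(h)$ by at most $C(h)\eta_h$. We take $\eta_h$ small
and integrate in $t$.
\end{proof}

\subsection{Review on manifolds with nonnegative Ricci curvature}
The facts in this subsection are used only in Section \ref{Harnack_sec}. Let $(M,g)$ be complete
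with $\Ric\geq0$. Let $P_t$ be its heat semigroup and $p_t$ its heat kernel. The Bishop--Gromov
inequality gives $|B_{2r}(x)|\leq 2^n|B_r(x)|$. By Li and Yau \cite{LY},
\begin{equation}\label{LYeq}
\frac{c}{|B_{\sqrt t}(x)|}e^{-Cd(x,y)^2/t}\leq p_t(x,y)\leq
\frac{C}{|B_{\sqrt t}(x)|}e^{-cd(x,y)^2/t}.
\end{equation}
We also have, see \cite[Section 4.7]{BGL},
\begin{equation}\label{gradP}
\|\nabla P_tf\|_\infty\leq Ct^{-1/2}\|f\|_\infty .
\end{equation}

\begin{lem}[Hessian estimate]\label{Boch_lem}
If $w\in W^{2,2}(B_{3r})$, then
$$\int_{B_r}|\nabla^2w|^2\leq C\int_{B_{3r}}\left((\Delta w)^2+r^{-4}w^2\right).$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{Boch_lem}]
By local approximation, we may take $w$ smooth. Let $\zeta$ be a Lipschitz cutoff function for $B_r$
in $B_{2r}$, with $|\nabla\zeta|\leq C/r$. Integrating Bochner's inequality against $\zeta^2$ gives
$$\int\zeta^2|\nabla^2w|^2\leq\int\zeta^2(\Delta w)^2
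+C\int\zeta|\nabla\zeta||\nabla w||\nabla^2w|.$$
We absorb the Hessian on the right, and apply Caccioppoli's inequality
$\int_{B_{2r}}|\nabla w|^2\leq C\int_{B_{3r}}(r^2(\Delta w)^2+r^{-2}w^2)$.
\end{proof}

\section{Concentration of the Ricci curvature}\label{curv_sec}

In this section we work with the linearized curvature only. The first lemma moves curvature from a
cube into a tube. Its constants do not depend on the radius of the tube.

\begin{lem}[One tube]\label{tube_lem}
There are absolute constants $c_1,C_1>0$ with the following property. For each $0<\rho\leq 1/2$
there is a smooth symmetric tensor $h_\rho$, compactly supported in the interior of $Q_2$, such that:
\begin{enumerate}
\item[(i)] $\delta+\cR(h_\rho)\geq\frac12\delta$ in $\R^3$, and
$\delta+\cR(h_\rho)\geq c_1\rho^{-7/4}\delta$ in the tube
$\{|x_1|,|x_2|\leq2\rho,\ |x_3|\leq1\}$;
\item[(ii)] $|\cH(h_\rho)|\leq C_1(x_1^2+x_2^2+\rho^2)^{-3/8}$;
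\item[(iii)] if $x_1,x_2\in[-2\rho,-\rho]$, then
$\cH_{33}(h_\rho)\geq c_1\rho^{-3/4}\chi(x_3)-C_1$.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{tube_lem}]
Let $\omega=(x_1^2+x_2^2+\rho^2)^{1/2}$ and $H=\omega^{1/4}$. For an absolute constant $\mu>0$ to be
chosen, put
$$\beta=\chi(x_1)\chi(x_2)\chi(x_3)H,\qquad h_\rho=-2\mu\beta\,\diag(4,4,1).$$
For $i,j\in\{1,2\}$, the formula for $\cR=\cR(h_\rho)$ gives
$$\mu^{-1}\cR_{ij}=4(\beta_{11}+\beta_{22}+\beta_{33})\delta_{ij}+\beta_{ij},\qquad
\mu^{-1}\cR_{i3}=4\beta_{i3},\qquad \mu^{-1}\cR_{33}=\beta_{11}+\beta_{22}+8\beta_{33}.$$
Where $\max(|x_1|,|x_2|)\geq1$, we have $\omega\geq1$ and hence $|\cR|\leq C\mu$.

Now let $|x_1|,|x_2|\leq1$, so that $\beta=\chi(x_3)H$ and $\omega\leq2$. We have
$$H_{ij}=\frac14\omega^{-7/4}\left(\delta_{ij}-\frac74\frac{x_ix_j}{\omega^2}\right).$$
One eigenvalue of this $2\times2$ matrix is $\frac14\omega^{-7/4}$, and the other is at least
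$-\frac3{16}\omega^{-7/4}$. Therefore
$$H_{11}+H_{22}\geq\frac1{16}\omega^{-7/4},\qquad
\bigl(4(H_{11}+H_{22})\delta_{ij}+H_{ij}\bigr)\geq\frac1{16}\omega^{-7/4}(\delta_{ij}).$$
Moreover $|\beta_{33}|\leq C$. For the mixed entries, $(\chi')^2\leq C\chi$ gives
$$4|(\beta_{13},\beta_{23})|\leq|\chi'(x_3)|\omega^{-3/4}\leq C\chi(x_3)^{1/2}\omega^{-7/8}
\leq\frac1{32}\chi(x_3)\omega^{-7/4}+C.$$
It follows that
$$\cR\geq\mu\left(\frac1{32}\chi(x_3)\omega^{-7/4}-C\right)\delta .$$
We fix $\mu$ so that $C\mu\leq1/2$ in both regions. Since $\omega\leq3\rho$ in the tube, (i) follows.

Part (ii) follows from $|D\beta|\leq C\omega^{-3/4}$. For (iii), we compute
$\cH_{33}(h_\rho)=\mu(\beta_3-\beta_1-\beta_2)$. Here $|\beta_3|\leq C$, and for
$x_1,x_2\in[-2\rho,-\rho]$,
$$-\beta_1-\beta_2=\frac14\chi(x_3)\omega^{-7/4}(|x_1|+|x_2|)
\geq\frac\rho2(3\rho)^{-7/4}\chi(x_3).\qedhere$$
\end{proof}

We now use the three axes in turn. For a positive integer $N$, let
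\begin{equation}\label{Zdef}
\begin{gathered}
\rho=\frac1{2N},\qquad \theta=c_1\rho^{-7/4},\qquad
T=\left\{-1+\frac{2j-1}N:\ 1\leq j\leq N\right\},\\
Z_i=\rho^{i-1}T\quad(i=1,2,3),\qquad Z=Z_1\times Z_2\times Z_3.
\end{gathered}
\end{equation}
The intervals of half-length $2\rho$ centered at the points of $T$ tile $[-1,1]$. Each $Z_i$ consists
of $N$ points at mutual distances at least $4\rho^3$. The cubes $z+Q_{2\rho^3}$, $z\in Z$, lie in
$Q_1$ and have disjoint interiors.

\begin{lem}[Three tubes]\label{three_lem}
Suppose that $\theta\geq1$. There is a smooth symmetric tensor $h^N$, compactly supported in the
interior of $Q_2$, such that $\delta+\cR(h^N)\geq\frac12\delta$ in $\R^3$ and
$$\delta+\cR(h^N)\geq\theta^3\delta\quad\text{in } z+Q_{2\rho^3}\ \text{ for every }z\in Z.$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{three_lem}]
Let $h^{(i)}$ be obtained from $h_\rho$ by permuting the coordinates so that its tube lies along the
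$x_i$-axis. Define
$$h^N(x)=h^{(1)}(x)
+\theta\rho^2\sum_{z\in Z_1\times\{0\}\times\{0\}}h^{(2)}\Bigl(\frac{x-z}\rho\Bigr)
+\theta^2\rho^4\sum_{z\in Z_1\times Z_2\times\{0\}}h^{(3)}\Bigl(\frac{x-z}{\rho^2}\Bigr).$$
The terms of the first sum are supported in the interiors of the cubes $z+\rho Q_2$. These cubes
tile the tube of $h^{(1)}$, where $\delta+\cR(h^{(1)})\geq\theta\delta$. After adding the first sum, we
therefore have in each of them
$$\delta+\cR\geq\theta\left(\delta+\cR(h^{(2)})\Bigl(\frac{x-z}\rho\Bigr)\right).$$
By Lemma \ref{tube_lem}(i), this is at least $\frac\theta2\delta$, and at least $\theta^2\delta$ in the
rescaled tube. The rescaled tubes are tiled by the cubes $z+\rho^2Q_2$ with
$z\in Z_1\times Z_2\times\{0\}$. The same argument for the second sum gives the lower bound
$\frac{\theta^2}2\delta$ in these cubes, and $\theta^3\delta$ in the cubes $z+\rho^3Q_2$ with $z\in Z$.
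\end{proof}

\section{Concentration of the Hessian and construction of a subsolution}\label{sub_sec}

In this section we modify a metric and a function together inside one cube. The result is
Proposition \ref{cube_prop}.

\subsection{Functions with prescribed diagonal Hessian}

\begin{lem}[Cutoff]\label{cut_lem}
There is an absolute constant $W\geq8$ such that, with $\tau=1/(8W)$, the following holds. Let
$q_1,q_2,q_3\in C_c^\infty(-4,4)$ satisfy $\int q_i=0$ and $\int|q_i|\leq60$. Then there is a smooth
function $\psi$, compactly supported in the interior of $Q_W$, such that $|\psi|+|D\psi|\leq C$,
\begin{equation}\label{psi_in}
D^2\psi=\diag\bigl(q_1(x_1),q_2(x_2),q_3(x_3)\bigr)\quad\text{in }Q_4,
\end{equation}
and, for each $i$,
\begin{equation}\label{psi_out}
\psi_{ii}(x)\geq-\frac\tau2\quad\text{whenever }q_i(x_i)\geq0.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma \ref{cut_lem}]
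Let $\varphi_i''=q_i$, with $\varphi_i(t)=0$ for $t\leq-4$. Then $\varphi_i'(t)=0$ for $|t|\geq4$, and
$|\varphi_i|+|\varphi_i'|\leq C$. Put
$$X(x)=\prod_{j=1}^3\chi(2x_j/W),\qquad\psi(x)=X(x)\sum_{j=1}^3\varphi_j(x_j).$$
Since $X=1$ in $Q_4$, we have (\ref{psi_in}). The product $X_i\varphi_i'(x_i)$ vanishes identically,
so
$$\psi_{ii}=Xq_i(x_i)+X_{ii}\sum_j\varphi_j(x_j)\geq Xq_i(x_i)-CW^{-2}.$$
The constant $C$ does not depend on $W$, so (\ref{psi_out}) holds for $W$ large.
\end{proof}

We fix $W$ and $\tau$ as in Lemma \ref{cut_lem}, and define
$$\Xi(t)=\tau\chi(t/W)-\xi(t),\qquad \nu=-\frac{2\int\chi}{\int\Xi}.$$
The function $\Xi$ is supported in $(-2W,2W)$ and satisfies
\begin{equation}\label{Xi_eq}
|\Xi|\leq1,\qquad\Xi(t)\geq0\ \text{ if }|t|\geq1,\qquad\Xi(t)=\tau\ \text{ if }1\leq|t|\leq W.
\end{equation}
Also $-\frac34\leq\int\Xi\leq-\frac12$ and $\int|\Xi|\leq\frac32$. In particular $4\leq\nu\leq16$.

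\subsection{Choice of constants}
We choose the remaining constants in the following order. All of them are absolute.

First, we choose $\kappa\in(0,1)$ so that, for all $a>0$,
\begin{equation}\label{kappa_eq}
|\nabla_g^2v-D^2v|\leq\frac{\tau a}{16}\quad\text{whenever }
|g-\delta|+|Dv-\one|\leq\frac1{10}\text{ and }|Dg|\leq\kappa a.
\end{equation}

Second, we choose $N$. With the notation (\ref{Zdef}), let
$$\lambda=\frac{2\rho^3}W=\frac1{4WN^3},\qquad b=\frac{\nu}{N\lambda}\geq2.$$
The quantity $\lambda^2\theta^3$ is a constant multiple of $N^{-6+21/4}=N^{-3/4}$, and
$\lambda^{-1/4}$ is a constant multiple of $N^{3/4}$. Hence we can fix $N$ so large that
\begin{equation}\label{N_eq}
\theta\geq1,\qquad\lambda^2\theta^3\geq\frac{4\nu}N,\qquad\frac\nu N\lambda^{-1/4}\leq\frac12.
\end{equation}

Third, we choose $\gamma>0$, and then $\varrho\in(0,1/2]$, so that
\begin{equation}\label{gamma_eq}
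\gamma\|h^N\|_{C^2}\leq\kappa,\qquad
\gamma\bigl(1+C_1+\sup|\cH(h^N)|\bigr)\leq\frac\tau8,\qquad
\gamma c_1\varrho^{-3/4}\geq2.
\end{equation}

Only the two tensors $h^N$ and $h_\varrho$ will be used. We fix $\eta\in(0,1/10]$ that is at most
$\eta_h$ for both of them. Finally, we fix $C_2\geq1$ so that $|h|+|D\psi|\leq C_2/2$ for both
tensors $h$ and all functions $\psi$ from Lemma \ref{cut_lem}.

\begin{defn}[Admissible pair]\label{adm_def}
Let $a,r>0$. A smooth metric $g$ and a smooth function $v$ on $Q_W$ form an
{\it $(a,r)$-admissible pair} if, in $Q_W$,
\begin{enumerate}
\item[(A1)] $\Ric(g)\geq r\delta$ and $|Dg|+|D^2g|\leq\kappa a$;
\item[(A2)] $v_{ii}\geq a\,\Xi(x_i)$ for $i=1,2,3$, and $|D^2v|\leq8a$;
\item[(A3)] $|g-\delta|+|Dv-\one|\leq\eta-C_2a$.
\end{enumerate}
\end{defn}

By (A2) and (\ref{Xi_eq}), $v_{ii}\geq-a$ in $Q_W$, and $v_{ii}\geq\tau a$ where $|x_i|\geq1$. So $D^2v$
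has a positive diagonal entry at each point outside $Q_1$. Note also that (A3) forces $a\leq\eta$.

Suppose that $(g,v)$ is $(a,r)$-admissible with $r\leq\gamma a$. Let $h$ be $h^N$ or $h_\varrho$, let
$\psi$ come from Lemma \ref{cut_lem}, and put
\begin{equation}\label{modif}
g'=g+rh,\qquad v'=v+a\psi .
\end{equation}
Then
\begin{equation}\label{close_eq}
|g'-\delta|+|Dv'-\one|\leq|g-\delta|+|Dv'-\one|+r|h|\leq\eta-\frac{C_2a}2 .
\end{equation}
Thus Lemma \ref{lin_lem} and (\ref{kappa_eq}) apply to $g$ and $v'$. They give, in $Q_W$,
\begin{gather}
\Ric(g')\geq r\Bigl(\delta+\cR(h)-\frac14\delta\Bigr)\geq\frac r4\delta,\label{Ric_new}\\
|\nabla^2_{g'}v'-D^2v'-r\cH(h)|\leq\frac{\tau a}{16}+\frac r4\leq\frac{\tau a}8.\label{Hess_new}
\end{gather}
We will use only two functions $\psi$, one in each of the next two lemmas, and they do not depend
on $(g,v,a,r)$. Hence there is an absolute constant $C_3$ such that, in both cases,
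\begin{equation}\label{Hess_up}
|\nabla_{g'}^2v'|\leq C_3a\quad\text{in }Q_W.
\end{equation}

\subsection{The inductive step and the last step}

\begin{lem}[Inductive step]\label{step_lem}
Let $(g,v)$ be $(a,r)$-admissible with $r\leq\gamma a$. There is a modification (\ref{modif}) with the
following properties:
\begin{enumerate}
\item[(i)] $\max_i(\nabla^2_{g'}v')_{ii}\geq\tau a/4$ in $Q_W\setminus\bigcup_{z\in Z}(z+\lambda Q_W)$;
\item[(ii)] for each $z\in Z$, the rescaling of $(g',v')$ at $z$ by the factor $\lambda$ is
$(a',r')$-admissible, where
$$a'=\frac\nu Na,\qquad r'=\frac{2\nu}Nr.$$
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{step_lem}]
We take $h=h^N$, and we take $\psi$ from Lemma \ref{cut_lem} with
$$q_i(t)=2\chi(t)+b\sum_{\zeta\in Z_i}\Xi\Bigl(\frac{t-\zeta}\lambda\Bigr).$$
These functions are supported in $(-2,2)$. Since $bN\lambda=\nu$, we have $\int q_i=0$ and
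$\int|q_i|\leq32$. The points of $Z_i$ are at least $2W\lambda$ apart, so at most two terms of the sum
are nonzero at any $t$. Hence $|q_i|\leq3b$. By (\ref{Xi_eq}),
\begin{equation}\label{q_pos}
q_i(t)\geq2\chi(t)\quad\text{if }|t-\zeta|\geq\lambda\text{ for all }\zeta\in Z_i.
\end{equation}
In particular $q_i(t)\geq0$ for $|t|\geq1$.

(i) Let $x$ be in the set in question. Suppose first that $|x_i|>1$ for some $i$. Then (A2) and
(\ref{psi_out}) give $v'_{ii}\geq\tau a/2$. Suppose next that $x\in Q_1$. Because $Z$ is a product set,
there is an $i$ such that $|x_i-\zeta|>W\lambda$ for all $\zeta\in Z_i$. Then (\ref{psi_in}) and
(\ref{q_pos}) give $v'_{ii}\geq-a+2a=a$. In both cases $v'_{ii}\geq\tau a/2$. By (\ref{gamma_eq}) we have
$r|\cH(h^N)|\leq\tau a/8$, so (i) follows from (\ref{Hess_new}).

(ii) Let $(\hat g,\hat v)$ be the rescaled pair. Note that $z+\lambda Q_W=z+Q_{2\rho^3}\subset Q_1$, and
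that $a'=b\lambda a\leq a/2$ by (\ref{N_eq}). Thus (A3) follows from (\ref{close_eq}).

By (\ref{Ric_new}), Lemma \ref{three_lem}, (\ref{scaling}) and (\ref{N_eq}),
$$\Ric(\hat g)\geq\frac12\lambda^2\theta^3r\,\delta\geq r'\delta.$$
By (\ref{gamma_eq}),
$$|D\hat g|+|D^2\hat g|\leq\lambda\bigl(\kappa a+\gamma a\|h^N\|_{C^2}\bigr)\leq2\lambda\kappa a\leq\kappa a'.$$
This proves (A1).

For (A2), let $x\in Q_W$ and $t=z_i+\lambda x_i$. Then $\chi(t)=1$. Every $\zeta\in Z_i$ other than
$z_i$ satisfies $|t-\zeta|\geq W\lambda$, so its term in $q_i(t)$ is nonnegative. Therefore
$$\hat v_{ii}(x)\geq\lambda\bigl(-a+2a+ba\,\Xi(x_i)\bigr)\geq a'\,\Xi(x_i).$$
Finally, $|D^2\hat v|\leq\lambda(8+3b)a\leq8a'$.
\end{proof}

The inductive step doubles the ratio $r/a$. When this ratio reaches $\gamma$, we can finish.

\begin{lem}[Last step]\label{last_lem}
Let $(g,v)$ be $(a,r)$-admissible with $r=\gamma a$. There is a modification (\ref{modif}) such that
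$\max_i(\nabla^2_{g'}v')_{ii}\geq\tau a/4$ in all of $Q_W$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{last_lem}]
We take $h=h_\varrho$. Let $J=[-2\varrho,-\varrho]$ and
$$q_0(t)=\chi(t/2)\left(2+(t^2+\varrho^2)^{-3/8}\right).$$
Then $\int q_0\leq16+\int_{-4}^4|t|^{-3/4}\,dt<30$. Let $q$ be $q_0$ minus a smooth nonnegative function
that is supported in $J$ and has the same integral as $q_0$. We take $\psi$ from Lemma \ref{cut_lem}
with $q_1=q_2=q$ and $q_3=0$. Write $S=\nabla^2_{g'}v'$, and let $x\in Q_W$. There are three cases.

\smallskip\noindent
{\bf Case 1:} $|x_i|>2$ for some $i$. Then $h$ vanishes near $x$, and $q_i(x_i)\geq0$. By (A2),
(\ref{psi_out}) and (\ref{Hess_new}),
$$S_{ii}\geq\tau a-\frac{\tau a}2-\frac{\tau a}8\geq\frac{\tau a}4 .$$

\noindent
{\bf Case 2:} $x\in Q_2$, and $x_i\notin J$ for some $i\in\{1,2\}$. By Lemma \ref{tube_lem}(ii) and
$\gamma C_1\leq1$, we have $r|\cH(h)|\leq a(x_i^2+\varrho^2)^{-3/8}$. Hence
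$$S_{ii}\geq-a+aq_0(x_i)-a(x_i^2+\varrho^2)^{-3/8}-\frac{\tau a}8=a-\frac{\tau a}8\geq\frac{\tau a}4 .$$

\noindent
{\bf Case 3:} $x\in Q_2$ and $x_1,x_2\in J$. Here $\psi_{33}=0$, and we use the Christoffel symbols.
By (A2), Lemma \ref{tube_lem}(iii) and (\ref{gamma_eq}),
$$S_{33}\geq a\,\Xi(x_3)+\gamma a\bigl(c_1\varrho^{-3/4}\chi(x_3)-C_1\bigr)-\frac{\tau a}8
\geq a\Bigl(\Xi(x_3)+2\chi(x_3)-\frac\tau4\Bigr).$$
We have $\Xi+2\chi\geq1$ on $[-1,1]$, and $\Xi+2\chi\geq\tau$ on the rest of $[-W,W]$. Hence
$S_{33}\geq\tau a/4$.
\end{proof}

\subsection{A subsolution in one cube}
The constants in the next proposition do not depend on the curvature bound $r$.

\begin{prop}[Subsolution in a cube]\label{cube_prop}
Let $(g,v)$ be $(a,r)$-admissible for some $r>0$. There is a smooth pair $(\tilde g,\tilde v)$ on $Q_W$,
equal to $(g,v)$ near $\p Q_W$, such that
$$\Ric(\tilde g)>0,\qquad|\tilde g-\delta|+|D\tilde v-\one|\leq\eta,\qquad
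\|\tilde g-g\|_{C^{1/4}}+\sup|\tilde v-v|\leq Ca.$$
Moreover, with $S=\nabla^2_{\tilde g}\tilde v$ and $K_1=4C_3/\tau$, at each point of $Q_W$ there is an
index $i$ such that
\begin{equation}\label{good_eq}
S_{ii}\geq\frac{\tau a}4\qquad\text{and}\qquad|S|\leq K_1S_{ii}.
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition \ref{cube_prop}]
Admissibility is preserved when $r$ is decreased. So we may assume that $r=2^{-k}\gamma a$ for an
integer $k\geq0$. Put
$$a_j=(\nu/N)^ja,\qquad r_j=2^{j-k}\gamma a_j\qquad(0\leq j\leq k).$$
We call $Q_W$ the cube of generation $0$. Suppose that $j<k$, and that $y+\lambda^jQ_W$ is a cube of
generation $j$ on which the current pair, rescaled by $\lambda^j$, is $(a_j,r_j)$-admissible. We apply
Lemma \ref{step_lem} to the rescaled pair and scale back. This produces $N^3$ cubes of generation
$j+1$, on which the pair rescaled by $\lambda^{j+1}$ is $(a_{j+1},r_{j+1})$-admissible. In each cube of
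generation $k$, we apply Lemma \ref{last_lem}.

There are finitely many modifications. Those of one generation are compactly supported in the
interiors of cubes whose interiors are disjoint. Thus the resulting pair $(\tilde g,\tilde v)$ is
smooth, and it equals $(g,v)$ near $\p Q_W$.

Let $x\in Q_W$, and let $j$ be the last generation with a cube containing $x$. The modifications of
later generations vanish near $x$. So (\ref{Ric_new}) gives $\Ric(\tilde g)>0$ at $x$, and
(\ref{close_eq}) gives $|\tilde g-\delta|+|D\tilde v-\one|\leq\eta$ there. By Lemma \ref{step_lem}(i)
or Lemma \ref{last_lem}, together with (\ref{Hess_up}) and (\ref{scaling}),
$$\max_iS_{ii}(x)\geq\frac\tau4a_j\lambda^{-j},\qquad|S(x)|\leq C_3a_j\lambda^{-j}.$$
Since $a_j\lambda^{-j}=b^ja\geq a$, this proves (\ref{good_eq}).

The change of $v$ in generation $j$ is at most $C\lambda^ja_j\leq C2^{-j}a$. The change $G_j$ of the
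metric satisfies $|G_j|+\lambda^j|DG_j|\leq Ca_j$. By (\ref{N_eq}),
$$\|G_j\|_{C^{1/4}}\leq Ca_j\lambda^{-j/4}\leq C2^{-j}a .$$
Summing over $j$ completes the proof.
\end{proof}

\section{Failure of the Harnack inequality}\label{fail_sec}

\begin{proof}[Proof of Theorem \ref{mainthm}]
It suffices to treat $n=3$. For $n>3$, we take the Riemannian product with $\R^{n-3}$, extend $A$ by
the identity, and let $u$ be independent of the new variables. Write $s=x_1+x_2+x_3$.

\smallskip\noindent
{\bf Step 1: the initial pair.} Let $g_0$ be the metric induced on $\R^3$ by the graph of
$\sigma(1+|x|^2)^{1/2}$, where $\sigma>0$. This function has positive definite Hessian, so $g_0$ has
positive sectional curvature by the Gauss equation. Moreover $g_0(-x)=g_0(x)$ and
$\|g_0-\delta\|_{C^2(\R^3)}\leq C\sigma^2$.

Let $\phi$ be a smooth $2W$-periodic function with $\phi''=\frac1{2W}-\xi$ on $[-W,W]$. It exists
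because the right hand side has mean zero. We have $\phi''\geq\Xi$ on $[-W,W]$, and $|\phi''|\leq1$. Put
$$v_0=s+a\sum_{i=1}^3\phi(x_i).$$
We tile $\R^3$ by the cubes $y+Q_W$, $y\in2W\mathbb Z^3$. We take $a$ small, and then $\sigma$ small
depending on $a$. Then, after a translation, $(g_0,v_0)$ is $(a,r_y)$-admissible on each tile, for some
$r_y>0$ that depends on the tile.

\smallskip\noindent
{\bf Step 2: the metric.} We apply Proposition \ref{cube_prop} in every tile contained in $\{s>0\}$.
These tiles cover $\{s>6W\}$. Let $v$ be the resulting function. In the tiles contained in $\{s<0\}$, we
modify the metric by reflection, so that the resulting metric $g$ satisfies $g(-x)=g(x)$.

Each modification vanishes near the boundary of its tile. Hence $g$ and $v$ are smooth on $\R^3$,
$\Ric(g)>0$, and
$$\|g-\delta\|_{C^{1/4}}\leq C(a+\sigma^2)\leq\e,\qquad|v-s|\leq Ca\leq1,$$
provided that $a$ and $\sigma$ are small. Since $|g-\delta|\leq1/10$ and $|Dv-\one|\leq 1/10$, the metric is
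complete and $|\nabla v|_g^2\leq4$.

\smallskip\noindent
{\bf Step 3: the operator.} Let $S=\nabla_g^2v$ and $K_2=4K_1+8$. For $i=1,2,3$, define
$$A_iY=Y+K_2\,g(\p_i,Y)\,\p_i .$$
Then $I\leq A_i\leq K_0I$, where $K_0=1+2K_2$ is an absolute constant. If $s(x)>6W$ and $i$ is the index in
(\ref{good_eq}), then at $x$
$$\trace(A_i\nabla^2v)=g^{jk}S_{jk}+K_2S_{ii}\geq-4|S|+K_2S_{ii}\geq8S_{ii}\geq2\tau a.$$
Thus the open sets $U_0=\{s<7W\}$ and $U_i=\{s>6W,\ \trace(A_i\nabla^2v)>\tau a\}$ cover $\R^3$. Take a
subordinate smooth partition of unity $\zeta_0,\dots,\zeta_3$, and put
$$A=\zeta_0I+\sum_{i=1}^3\zeta_iA_i\quad\text{in }\{s\geq0\},\qquad A(x)=A(-x)\quad\text{in }\{s<0\}.$$
The field $A$ equals $I$ near $\{s=0\}$, so it is smooth. It satisfies (\ref{ellip}) with $K=K_0$. The
operator $L$ commutes with the reflection $x\mapsto-x$, and
\begin{equation}\label{drift_eq}
Lv\geq\tau a\quad\text{in }\{s\geq7W\}.
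\end{equation}

\noindent
{\bf Step 4: the solution.} Let $\alpha=\tau a/(4K_0)$ and
$$\Phi=\max\left\{0,\ 1-e^{-\alpha(v-7W-1)}\right\}.$$
Then $0\leq\Phi<1$, and $\Phi\to1$ uniformly as $s\to\infty$. In the open set $\{\Phi>0\}$, we have
$s>7W$. There (\ref{drift_eq}) gives
$$L\Phi=\alpha e^{-\alpha(v-7W-1)}\bigl(Lv-\alpha\,g(A\nabla v,\nabla v)\bigr)\geq0 .$$
The functions $\Phi(x)$ and $\Phi(-x)$ are never both positive. Let $u_R$ solve $Lu_R=0$ in the
Euclidean ball $\{|x|<R\}$, with boundary values $\Phi(x)-\Phi(-x)$. The maximum principle gives
$|u_R|\leq1$. The boundary values are at least $2\Phi-1$. Comparing in $\{\Phi>0\}$, and then
reflecting, we obtain
$$2\Phi(x)-1\leq u_R(x)\leq1-2\Phi(-x)\qquad\text{for }|x|<R.$$
The coefficients of $L$ are smooth. By the interior Schauder estimates \cite[Chapter 6]{GT}, a
subsequence of $u_R$ converges, as $R\to\infty$, to a smooth solution $u$ in $\R^3$ with the same bounds.
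Hence $|u|\leq1$, and $u\to\pm1$ uniformly as $s\to\pm\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimthm}]
By taking products with lines, we may assume that $n=2m+2$. Let $p=m^{-1/2}$ and $q=p(1-2p)$. Then
$$q>0,\qquad q(1+q)\leq p(1-p),\qquad m(p-Kq)=-2.$$
On $M=\R^{m+1}\times S^m\times\R$, with polar coordinates in the first factor, consider the smooth
complete metric
$$g=dr^2+f_1^2g_{S^m}+f_2^2g_{S^m}+dt^2,\qquad
f_1=r(1+r^2)^{\frac{p-1}2},\quad f_2=\sigma(1+r^2)^{-\frac q2}.$$
Its Ricci tensor is diagonal and vanishes on $\p_t$. In the radial direction it equals
$$-m\Bigl(\frac{f_1''}{f_1}+\frac{f_2''}{f_2}\Bigr)
=m\,\frac{(1-p)(3+pr^2)+q-q(1+q)r^2}{(1+r^2)^2}\geq0 .$$
On unit vectors tangent to the $i$-th sphere, it equals
$$-\frac{f_i''}{f_i}+(m-1)\frac{1-(f_i')^2}{f_i^2}-m\frac{f_1'f_2'}{f_1f_2}.$$
The last term is nonnegative, since $f_1'>0\geq f_2'$. For $i=1$, the other two terms are nonnegative
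because $f_1''\leq0$ and $f_1'\leq1$. For $i=2$, their sum is at least $(m-1)\sigma^{-2}-C(m)$. Thus
$\Ric\geq0$ when $\sigma$ is small.

Let $A=KI$ on the tangent spaces of the second sphere, and $A=I$ on their orthogonal complements.
On functions of $(r,t)$,
$$Lu=J^{-1}(Ju_r)_r+u_{tt},\qquad J=f_1^mf_2^{Km}.$$
As $r\to\infty$, the weight $J$ is asymptotic to a positive multiple of $r^{-2}$. Define $\Psi(r)$ by
$\Psi(0)=0$ and $\Psi'=2J^{-1}\int_0^rJ$. Then $\Psi$ is a smooth nonnegative function of $r^2$, it
satisfies $L\Psi=2$, and $\Psi(r)/r^3$ has a positive limit at infinity.

The function $u=\Psi(r)+4R^2-t^2$ solves $Lu=0$. It is nonnegative in the ball $B_{2R}$ centered at a
point with $r=t=0$. It equals $4R^2$ at the center, while $\sup_{B_R}u\geq\Psi(R/2)$. Letting
$R\to\infty$ shows that (\ref{HI}) fails.
\end{proof}

\section{Harnack inequality for small ellipticity ratio}\label{Harnack_sec}

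In this section we prove Theorem \ref{smallthm}. Throughout, $(M,g)$ is complete with $\Ric\geq0$.
Since the distance function is not available as a barrier for $L$, we build barriers from the
resolvent of the Laplacian.

\subsection{A resolvent estimate}
Let $\mathcal X$ be the Banach space of locally square integrable functions $F$ with finite Morrey
norm
$$\|F\|_*=\sup_{x\in M,\ 0<r\leq1}r^{3/2}\left(\frac1{|B_r(x)|}\int_{B_r(x)}|F|^2\right)^{1/2}.$$
We use the same norm for tensors. Let $GF=\int_0^\infty e^{-t}P_tF\,dt$.

\begin{lem}[Resolvent estimate]\label{res_lem}
If $F\in\mathcal X$, then $w=GF$ belongs to $W^{2,2}_{\rm loc}(M)$, solves $w-\Delta w=F$, and satisfies
$$\|w\|_\infty+\|\nabla^2w\|_*\leq C\|F\|_*.$$
\end{lem}
\begin{proof}[Proof of Lemma \ref{res_lem}]
Let $\|F\|_*=1$. The average of $|F|^2$ over any ball of radius $r$ is at most $C(1+r^{-3})$. For $r>1$,
this follows by covering with unit balls and using volume doubling. Summing (\ref{LYeq}) over dyadic
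annuli gives $P_t|F|\leq C(1+t^{-3/4})$. Applying (\ref{gradP}) to $P_{t/2}F$, we then get
$$|\nabla P_tF|\leq Ct^{-1/2}(1+t^{-3/4}).$$
In particular $G|F|\leq C$. By Fubini's theorem, $w-\Delta w=F$ in the sense of distributions, and so
$w\in W^{2,2}_{\rm loc}$. If $r\leq1$ and $d(x,y)\leq3r$, then
$$|w(x)-w(y)|\leq C\int_0^{r^2}t^{-3/4}\,dt
+Cr\int_{r^2}^\infty e^{-t}t^{-1/2}(1+t^{-3/4})\,dt\leq Cr^{1/2}.$$
We apply Lemma \ref{Boch_lem} to $w-w(x)$ in $B_{3r}(x)$. Together with volume doubling, it bounds the
average of $|\nabla^2w|^2$ over $B_r(x)$ by $Cr^{-3}$.
\end{proof}

\subsection{Measure and doubling estimate}

\begin{lem}[Growth lemma]\label{growth_lem}
There are $\e_n,c_0\in(0,1)$ and $\Lambda\geq3$, depending only on $n$, with the following property.
Assume (\ref{ellip}) with $K=1+\e_n$. Let $u\in C^2(B_{\Lambda r})$ satisfy $u\geq0$ and $Lu\leq0$. If $t>0$
and
$$|\{u\geq t\}\cap B_r|\geq\frac12|B_r|,$$
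then $u\geq c_0t$ in $B_{2r}$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{growth_lem}]
After scaling the metric and the function, we may assume that $r=1$ and $t=2$. Choose
$f\in C_c^\infty(\{u>1\}\cap B_1)$ with $0\leq f\leq1$ and $\int f\geq\frac14|B_1|$. By (\ref{LYeq}) and
volume doubling, there are $\mu>0$ and $\Lambda\geq3$, depending only on $n$, such that
\begin{equation}\label{Gf_eq}
0\leq Gf\leq1,\qquad Gf\geq4\mu\ \text{ in }B_2,\qquad Gf\leq\mu\ \text{ outside }B_{\Lambda-1}.
\end{equation}

Since $\nabla^2u$ is continuous, freezing $A$ in local orthonormal frames and using a partition of
unity gives a smooth field $\tilde A$ on $M$ with $I\leq\tilde A\leq(1+\e_n)I$ and
$$\tilde Lu:=\trace(\tilde A\nabla^2u)<\mu\quad\text{in }\overline{B_{\Lambda-1}}.$$
By Lemma \ref{res_lem}, the linear map $F\mapsto\trace\bigl((\tilde A-I)\nabla^2GF\bigr)$ has norm at most
$C\e_n$ on $\mathcal X$. Hence, for small $\e_n$, the equation
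$$F=f+\trace\bigl((\tilde A-I)\nabla^2GF\bigr)$$
has a solution with $\|F-f\|_*\leq C\e_n$. Let $w=GF$. Then $\tilde Lw=w-f$, so $w$ is smooth by
elliptic regularity. Decreasing $\e_n$, we have $\|w-Gf\|_\infty\leq\mu$.

Suppose that $w-2\mu-u$ has a positive maximum over $\overline{B_{\Lambda-1}}$. By (\ref{Gf_eq}), it is
attained at a point of the open ball. At this point, $u<w-2\mu<1$, so $f=0$, and also $w>2\mu$. Then
$\tilde L(w-u)>w-\mu>0$, which is impossible at an interior maximum. Therefore
$u\geq w-2\mu\geq\mu$ in $B_2$. We take $c_0=\mu/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smallthm}]
Let $u$ solve $Lu=0$ in a ball $B_{\Lambda r}$ and be bounded there. We apply Lemma \ref{growth_lem} to
either $u-\inf u$ or $\sup u-u$, with $t$ equal to half the oscillation. This gives
\begin{equation}\label{osc_eq}
\osc_{B_r}u\leq\Bigl(1-\frac{c_0}2\Bigr)\osc_{B_{\Lambda r}}u .
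\end{equation}

Now let $u\geq0$ be a solution in $B_{2\Lambda+1}(x_0)$. Define $\beta>0$ by $2^{-\beta}=c_0$, and let
$$H=\max_{\overline{B_1(x_0)}}\bigl(1-d(x_0,\cdot)\bigr)^\beta u .$$
We claim that $H\leq C\inf_{B_1(x_0)}u$. We may assume that $H>0$. Let the maximum be attained at $y$,
and put $r=(1-d(x_0,y))/2$. Then
$$H=(2r)^\beta u(y),\qquad u\leq2^\beta u(y)\ \text{ in }B_r(y).$$
Iterating (\ref{osc_eq}), we find $\sigma=\sigma(n)\in(0,1)$ such that $u\geq u(y)/2$ in $B_{\sigma r}(y)$.
Choose the integer $k$ with $2\leq2^k\sigma r<4$. We apply Lemma \ref{growth_lem} $k$ times to balls
centered at $y$, doubling the radius each time. All the enlarged balls lie in
$B_{2\Lambda}(y)\subset B_{2\Lambda+1}(x_0)$. We obtain
$$u\geq2^{-k\beta}\,\frac{u(y)}2\geq\frac12\Bigl(\frac\sigma8\Bigr)^\beta H
\quad\text{in }B_2(y)\supset B_1(x_0).$$
This proves the claim. It follows that
$$\sup_{B_{1/2}(x_0)}u\leq2^\beta H\leq C\inf_{B_{1/2}(x_0)}u .$$

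The hypotheses are invariant under scaling of the metric. So, for a nonnegative solution in $B_{2R}$,
the same inequality holds in every ball of radius $R/(4\Lambda+2)$ centered in $B_R$. Each point of $B_R$
is joined to the center by a chain of at most $C$ such balls along a minimizing geodesic. This gives
(\ref{HI}).
\end{proof}

\end{document}
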